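\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\C{\mathbb C}
\def\CC{\overline{\mathbb C}}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\P{\mathcal P}
\def\Re{\operatorname{Re}}
\def\Res{\operatorname{Res}}
\def\zb{\bar z}
\def\cqfd{\hfill$\Box$\medskip}

\begin{document}
\title{Classification of Alexandrov-embedded $n$-noids and mean convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract: we classify the Alexandrov-embedded minimal surfaces of genus zero with $n$ catenoidal ends, with no symmetry assumption. There is exactly one for each conformal type and each choice of necksizes satisfying the polygon inequalities. All are non-degenerate, and exactly $(n-2)!$ have a given generic flux. By the same method, Alexandrov-embedded mean convex spheres correspond bijectively to Riemannian metrics on the 2-sphere, up to scaling.}

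\section{Introduction}
Surfaces of constant mean curvature one (CMC-1) with small necks are assembled from Delaunay tubes meeting at junctions. In the construction of Kapouleas \cite{kapouleas}, which Traizet \cite{coplanar} recovered for planar graphs by opening nodes in the DPW method, the junctions are round spheres. A junction may also be a small copy of an $n$-noid, that is, a minimal surface with $n$ catenoidal ends \cite{MP,minoids}. For this purpose the $n$-noid should be Alexandrov-embedded and non-degenerate. Spherical junctions are easy to list: there is one for each balanced system of forces with distinct directions. The main purpose of this paper is to list the minimal junctions of genus zero.
\medskip

The existing classifications rest on a plane of symmetry. When the ends are co-planar, Alexandrov reflection cuts the surface into two graphs, which can be studied by conjugation. In this way Cos\'\i n and Ros \cite{cosin-ros} identified the co-planar Alexandrov-embedded $n$-noids of genus zero with immersed polygonal disks and proved that they are non-degenerate. Gro\ss e-Brauckmann, Kusner and Sullivan \cite{GKS} classified their CMC-1 counterparts. In the absence of symmetry, Kato, Umehara and Yamada \cite{KUY} proved that almost every balanced system of forces is realized by an immersed $n$-noid, but their method gives no control on embeddedness.
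\medskip

For the general case, Kusner \cite{kusner} proposed to classify Alexandrov-embedded CMC-1 surfaces by their conformal type and necksizes (see also \cite{MPP}). He asked which data occur, how many surfaces share them, whether the moduli space is connected and aspherical, and how Alexandrov-embeddedness can be detected by a computation. We answer these questions for minimal $n$-noids of genus zero, and bound the number of surfaces with given data in every genus. We do not settle them for the CMC-1 surfaces themselves. We also solve the problem of prescribing the forces outside an explicit set of codimension two, and we classify the Alexandrov-embedded spheres of positive mean curvature.
\medskip

Our substitute for reflection is spectral. Hijazi, Montiel and Zhang \cite{HMZ,HM} showed that the spinor of a compact mean convex boundary is a {\em first} eigenspinor of a Dirac operator. We prove a version of this for catenoidal ends, where the operator becomes an $n\times n$ matrix. The main new point is the converse in genus zero: a first eigenspinor never vanishes, is unique up to the obvious symmetries, and defines an Alexandrov-embedded surface.

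\section{Main results}
Let $X$ be a compact connected Riemann surface and $M=X\setminus\{p_1,\dots,p_n\}$, where $n=0$ is allowed. For a conformal immersion $F:M\to\R^3$, let $N$ be the unit normal opposite to $F_x\times F_y$, where $z=x+iy$ is a local coordinate. Let $H$ be the average of the principal curvatures with respect to $N$. We call $F$ mean convex if $H>0$. Rigid motions and similarities are assumed to preserve orientation.

\begin{definition}
The immersion $F$ is Alexandrov-embedded if $X$ is the boundary of a compact connected 3-manifold $\overline W$ and $F$ extends to a proper local diffeomorphism
$G:W=\overline W\setminus\{p_1,\dots,p_n\}\to\R^3$, with $N$ pointing into $W$.
\end{definition}

\begin{definition}
An $n$-noid of genus $g$ is a conformal minimal immersion $F:M\to\R^3$, where $X$ has genus $g$, with a catenoidal end at each $p_j$. The ends are labelled. If $N_j$ is the limit normal at $p_j$, then
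$$\langle F,N_j\rangle=\tau_j\log|F|+O(1)\quad\mbox{with }\tau_j\neq0.$$
We call $\tau_j$ the necksize and $v_j=\tau_jN_j$ the force of the end (its flux divided by $2\pi$). The $n$-noid is non-degenerate if no non-zero Jacobi field is $o(|F|^{-1})$ at all ends.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $p_1,\dots,p_n$ be distinct points of the Riemann sphere $\CC$ and let $\tau_1,\dots,\tau_n$ be real numbers.
\begin{enumerate}
\item An Alexandrov-embedded $n$-noid $F:\CC\setminus\{p_1,\dots,p_n\}\to\R^3$ with necksizes $\tau_j$ exists if and only if
\begin{equation}\label{eq:polygon}
0<\tau_j<\sum_{k\neq j}\tau_k\quad\mbox{for all }j.
\end{equation}
\item It is unique up to rigid motion.
\item It depends real-analytically on $(p,\tau)$.
\item It is non-degenerate.
\end{enumerate}
\end{theorem}

The moduli space is therefore the product of the moduli space of $n$-pointed spheres with an open convex cone. In particular it is a connected aspherical manifold of dimension $3n-6$. Proposition \ref{prop:criterion} gives the Weierstrass data of all these surfaces in terms of one eigenvector of an explicit matrix.

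Mazzeo and Pacard \cite{MP} proved that a non-degenerate Alexandrov-embedded $n$-noid is the limit, after dilation, of a family of Alexandrov-embedded CMC-1 surfaces of the same topology with Delaunay ends. This gives:

\begin{corollary}
For every $(p,\tau)$ satisfying \eqref{eq:polygon}, there is a family of Alexandrov-embedded CMC-1 surfaces of genus zero with $n$ Delaunay ends whose blow-up limit is the $n$-noid of Theorem \ref{thm:main}.
\end{corollary}

The forces of an $n$-noid lie in $V_n=\{v\in(\R^3)^n:\sum v_j=0\}$.

\begin{definition}
We say that $v\in V_n$ is indecomposable if $v_j\times\sum_{i\in I}v_i\neq0$ for every $j$ and every non-empty proper subset $I$ of $\{1,\dots,n\}\setminus\{j\}$.
\end{definition}

\begin{theorem}\label{thm:flux}
Let $n\geq3$ and let $v\in V_n$ be indecomposable. Up to translation and reparametrization, there are at least one and at most $(n-2)!$ Alexandrov-embedded $n$-noids of genus zero with forces $v$. There are exactly $(n-2)!$ if $v$ lies outside a proper algebraic subset of $V_n$.
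\end{theorem}

The next result is an analogue, for mean convex surfaces, of the solution of the Weyl problem. It has no curvature hypothesis. Note that $H^2|dF|^2$ is invariant under similarities.

\begin{theorem}\label{thm:sphere}
Let $\gamma$ be any smooth Riemannian metric on the oriented 2-sphere, and let $\lambda_1(\gamma)$ be the smallest positive eigenvalue of its Dirac operator.
\begin{enumerate}
\item There is an Alexandrov-embedded mean convex immersion $F$, unique up to similarity, such that $H^2|dF|^2$ is a constant multiple of $\gamma$. The constant is $\lambda_1(\gamma)^2$.
\item A mean convex immersion $F$ of the sphere is Alexandrov-embedded if and only if $\lambda_1(H^2|dF|^2)=1$.
\end{enumerate}
\end{theorem}

Uniqueness holds in every genus once the induced spin structure is fixed. There are $4^g$ spin structures, so at most $4^g$ surfaces share the data below.

\begin{theorem}\label{thm:unique}
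Let $F,F':M\to\R^3$ be Alexandrov-embedded conformal immersions inducing the same spin structure on $X$. They differ by a rigid motion in each of the following cases:
\begin{enumerate}
\item they are $n$-noids with the same necksizes, and the forces of $F$ are not all parallel;
\item $M=X$, they are mean convex, and $H\,dA=H'\,dA'$.
\end{enumerate}
\end{theorem}

\section{Background}
\subsection{The spinor representation}
We refer to \cite{KS,KPP} for this material. For $a,b\in\C^2$, put $Ja=(-\bar a_2,\bar a_1)$ and
$$\omega(a,b)=\big(a_1b_1-a_2b_2,\;i(a_1b_1+a_2b_2),\;a_1b_2+a_2b_1\big),\qquad
\nu(a)=\frac{\omega(a,Ja)}{|a|^2}.$$
The form $\omega$ identifies the symmetric square of $\C^2$ with $\C^3$. The group $SU(2)$ commutes with $J$ and acts on $\C^3$ by real rotations. Reducing to $a=(1,0)$, one checks the following for non-zero $a,b$:
\begin{itemize}
\item $\nu(a)$ is a real unit vector. We have $\nu(a)=\nu(b)$ if and only if $a,b$ are proportional, and $\nu(a)=-\nu(b)$ if and only if they are orthogonal.
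\item $\omega(a,b)$ is real if and only if $b\in\R Ja$. It is then parallel to $\nu(a)$.
\end{itemize}

A conformal immersion $F$ determines a square root $S$ of the canonical bundle, called its spin structure. It also determines, up to sign, a nowhere vanishing pair $s=(s_1,s_2)$ of sections of $S$ such that
\begin{equation}\label{eq:weierstrass}
dF=\Re\big(\omega(s,s)\,dz\big).
\end{equation}
The induced metric is $|s|^4|dz|^2$ and $N=\nu(s)$. Since $F_{z\zb}=\omega(s,s_{\zb})$,
\begin{equation}\label{eq:dirac}
2s_{\zb}=UJs\quad\mbox{with}\quad U=H|s|^2.
\end{equation}
Conversely, if $s$ solves $2s_{\zb}=UJs$ with $U$ real, the form \eqref{eq:weierstrass} is closed.

\subsection{Catenoidal ends}
If $f$ is a meromorphic section of $S$ with at most a simple pole at $p_j$, we write, in a coordinate centered at $p_j$,
$$f=c_j(f)\,z^{-1}+b_j(f)+O(z).$$
For an $n$-noid, $\partial F$ has double poles, so $S$ extends to $X$ and $s$ has simple poles at the ends. We write $c_j,b_j\in\C^2$ for the coefficients of $s$. The period at $p_j$ vanishes exactly when the residue $2\omega(c_j,b_j)$ is real, and the end is catenoidal when moreover this residue is non-zero. These two conditions say that $c_j\neq0$ and
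\begin{equation}\label{eq:end}
c_j=m_jJb_j\quad\mbox{for some }m_j\in\R^*.
\end{equation}
In particular $c_j\perp b_j$. Integrating \eqref{eq:weierstrass} gives
$F=-\Re(\omega(c_j,c_j)/z)-v_j\log|z|+O(1)$ with
\begin{equation}\label{eq:tau}
N_j=\nu(c_j),\qquad v_j=-2\omega(c_j,b_j),\qquad
\frac{\tau_j}2=m_j|b_j|^2=\frac{|c_j|^2}{m_j}=\det(b_j,c_j).
\end{equation}
The end is a graph over an exterior domain of $N_j^\perp$, with gradient $O(|F|^{-1})$ and Hessian $O(|F|^{-2})$. By the Residue Theorem, $\sum v_j=0$.

\subsection{An integral identity}
Let $F$ be Alexandrov-embedded. We give $W$ the flat metric induced by $G$, which is complete because $G$ is proper. Put
$$\sigma(x)=\sum x_a\sigma_a=\begin{pmatrix}x_3&-x_1-ix_2\\-x_1+ix_2&-x_3\end{pmatrix},
\qquad \D=\sum\sigma_a\partial_a.$$
To a function $\xi=(\alpha,\beta):W\to\C^2$ we associate two sections of $S$ over $M$:
$$f_\xi=\alpha s_1+\beta s_2,\qquad h_\xi=\bar\alpha s_2-\bar\beta s_1.$$
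They determine $\xi$ on $M$ and can be prescribed arbitrarily. The equations $f_\xi=0$ and $h_\xi=0$ define the two eigenlines of $\sigma(N)$. The next lemma is the flat case of the spinorial Reilly formula \cite{HMZ}.

\begin{lemma}\label{lem:identity}
If $\xi$ is smooth and bounded, and $\nabla\xi=O(|G|^{-3})$ at infinity, then with $f=f_\xi$ and $h=h_\xi$,
\begin{equation}\label{eq:reilly}
\int_W|\D\xi|^2-|\nabla\xi|^2=\int_M\Big(U(|f|^2+|h|^2)+2\Re(hf_{\zb}-fh_{\zb})\Big)dx\,dy.
\end{equation}
\end{lemma}
Proof: since $\sigma_1\sigma_2=-i\sigma_3$ and cyclically, the integrand on the left is the exterior derivative of the 2-form $\Re(i\,\xi^*\sigma(dG)\wedge d\xi)$. On $M$, the matrix $\sigma(F_z)$ is the product of the column $(s_2,-s_1)$ by the row $(s_1,s_2)$. So by Equation \eqref{eq:dirac},
$$\xi^*\sigma(F_z)\xi_{\zb}=h\big(f_{\zb}+\tfrac12U\bar h\big),\qquad
\xi^*\sigma(F_{\zb})\xi_z=\overline{f\big(h_{\zb}-\tfrac12U\bar f\big)}.$$
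Apply Stokes' Theorem on $\{|G|\leq r\}$. The level set $|G|=r$ has area $O(r^2)$ by Lemma \ref{lem:ends} below, so its contribution tends to zero.\cqfd

\section{Strategy}
Equation \eqref{eq:end} is formally Equation \eqref{eq:dirac} with $U=2\pi\sum m_j\delta_{p_j}$. We use this only as a guide, but it explains why $n$-noids and closed mean convex surfaces can be treated together. Once the masses $m_j$, or the function $U$, are given, the equation for $s$ is a linear eigenvalue problem.

In Section \ref{sec:inequality} we show that an Alexandrov-embedded surface comes from the extreme eigenvalue, and deduce uniqueness. In genus zero, a solution with a zero could be multiplied by a M\"obius function with a pole there, and this contradicts extremality. Hence the extreme eigenvectors form a connected family of immersions. By the maximum principle (Appendix \ref{app}), all are Alexandrov-embedded as soon as one is. The necksizes are then prescribed by minimizing a function of the masses.

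\section{The ends of the filling}
Let $F:M\to\R^3$ be a proper immersion, not necessarily minimal. We call a radius $R$ admissible if $F$ is transverse to all spheres $|x|=r\geq R$, and $\{|F|\geq R\}$ consists of $n$ disjoint punctured disks $E_j$, on each of which $F$ is injective. We then denote by $\Omega_j$ the closed region of $\{|x|\geq R\}$ bounded by $F(E_j)$ into which $N$ points. For an $n$-noid, every large radius is admissible.

\begin{lemma}\label{lem:ends}
If $F$ is Alexandrov-embedded and $R$ is admissible, then $\{|G|\geq R\}$ has $n$ components, and $G$ maps them diffeomorphically onto $\Omega_1,\dots,\Omega_n$.
\end{lemma}
Proof: over $[R,\infty)$, the function $|G|$ and its restriction to $M$ are proper submersions. So $\{|G|\geq R\}$ is a product with $[R,\infty)$. Its components therefore correspond to the $n$ ends of $W$, and the $j$-th one meets $M$ along $E_j$. Its slice at level $r$ is a compact connected surface with one boundary curve. This slice is immersed in the sphere of radius $r$, with embedded boundary. Adding the spherical disk on the other side of that curve gives a covering of the sphere, which must have one sheet.\cqfd

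\begin{lemma}\label{lem:sign}
An Alexandrov-embedded $n$-noid has $m_j>0$ for all $j$.
\end{lemma}
Proof: assume that $m_j<0$, and let $P_t=\{\langle x,N_j\rangle\geq t\}$. Then $\Omega_j$ contains $P_t$ for large $t$, and contains every $P_t$ up to a bounded set. Continue the inverse of $G$ from $\Omega_j$ to $P_t$ as $t$ decreases. By completeness this can be done until the lift of $P_t$ first touches $M$, and this must happen because $W\neq\R^3$. At the contact point the minimal surface lies on one side of its tangent plane. So it is flat, a contradiction.\cqfd

\section{The fundamental inequality}\label{sec:inequality}
For an $n$-noid of any genus, and a meromorphic section $f$ of $S$ with at most simple poles at the ends and no other pole, define
$$Q(f)=\sum_{j=1}^n\Big(\frac{|c_j(f)|^2}{m_j}-m_j|b_j(f)|^2\Big).$$
For a closed mean convex surface and a smooth section $f$ of $S$, define
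$$Q(f)=\int_X\Big(\frac{4|f_{\zb}|^2}{U}-U|f|^2\Big)dx\,dy.$$

\begin{proposition}\label{prop:Q}
In both cases, if $F$ is Alexandrov-embedded then $Q\geq0$, and $Q(f)=0$ only if $f$ is a constant linear combination of $s_1$ and $s_2$.
\end{proposition}

The closed case is due to Hijazi and Montiel \cite{HM}. For $n$-noids, $Q$ plays the part of the mass in Witten's proof of the Positive Mass Theorem \cite{witten}. We need the following lemma.

\begin{lemma}\label{lem:dense}
The functions $\D\chi$, where $\chi:W\to\C^2$ is smooth with compact support and $f_\chi=0$, are dense in $L^2(W,\C^2)$.
\end{lemma}
Proof: let $\eta$ be orthogonal to all of them. It is a weak solution of $\D\eta=0$ with the adjoint boundary condition $h_\eta=0$. This is the local condition $\sigma(N)\eta=\eta$, which is elliptic because $\sigma(N)$ anticommutes with $\sigma(e)$ for $e$ tangent to $M$. Weak solutions of such problems are smooth up to the boundary \cite{BB}. For a real function $\theta$ with compact support, Lemma \ref{lem:identity} gives
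$$\int_W|\nabla(\theta\eta)|^2+\int_MH\theta^2|\eta|^2dA=\int_W|\nabla\theta|^2|\eta|^2.$$
Let $\theta\to1$ with $\sup|\nabla\theta|\to0$. Then $\eta$ is constant. It vanishes because either $H>0$ or $W$ has infinite volume.\cqfd

Proof of Proposition \ref{prop:Q}: we first find $\xi_0$ with $f_{\xi_0}=f$ and $\nabla\xi_0\in L^2$ such that
\begin{equation}\label{eq:mass}
\int_W|\nabla\xi|^2-|\D\xi|^2\leq C\,Q(f)
\end{equation}
for every $\xi=\xi_0+\chi$ with $\chi$ as in Lemma \ref{lem:dense}. Here $C=1$ or $2\pi$.

In the closed case any $\xi_0$ with $f_{\xi_0}=f$ will do. Indeed, after an integration by parts, the right side of \eqref{eq:reilly} is
$\int U(|f|^2+|h|^2)+4\Re(hf_{\zb})\geq-Q(f)$.

For an $n$-noid, since $b_j$ and $c_j$ are independent, there is a constant $\xi_j=(\alpha_j,\beta_j)$ such that $f-\alpha_js_1-\beta_js_2=O(z)$ at $p_j$. Choose a smooth section $h$ over $M$ equal to $\bar\alpha_js_2-\bar\beta_js_1$ near each $p_j$. The pair $(f,h)$ defines $\xi_0$ on $M$, and near $p_j$
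$$\xi_0-\xi_j=(f-\alpha_js_1-\beta_js_2)\,\frac{\bar s}{|s|^2}=O(|F|^{-2}),$$
with gradient $O(|F|^{-3})$. Far out in $\Omega_j$, extend this difference to be constant in the direction $N_j$, and multiply it by an angular cutoff equal to one near $N_j^\perp$ and zero near $N_j$. By Lemma \ref{lem:ends}, we obtain an extension of $\xi_0$ to $W$ with $\nabla\xi_0=O(|G|^{-3})$.

Adding $\chi$ changes $h$ only on a compact subset of $M$. By Equation \eqref{eq:end},
$$c_j(h)=m_j\overline{b_j(f)},\qquad b_j(h)=-\overline{c_j(f)}/m_j.$$
So the right side of \eqref{eq:reilly} is
$$-2\Re\int_M(fh)_{\zb}\,dx\,dy=2\pi\Re\sum_j\Res_{p_j}(fh)=-2\pi Q(f).$$
This proves \eqref{eq:mass}.

By Lemma \ref{lem:dense}, there is a sequence of such $\xi$ with $\D\xi\to0$ in $L^2$. Hence $Q(f)\geq0$. If $Q(f)=0$, then $\nabla\xi\to0$ in $L^2$. By the Poincar\'e and trace inequalities, on each compact domain of $M$ the section $f$ is then an $L^2$ limit of constant combinations of $s_1$ and $s_2$. So it is such a combination.\cqfd

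Proof of Theorem \ref{thm:unique}: let $s,s'$ be the spinors of $F,F'$ and $Q,Q'$ their quadratic forms. In case (1), Equation \eqref{eq:tau} gives
$$Q(s_1')+Q(s_2')=\sum_j\frac{\tau_j}2\Big(\frac{m_j'}{m_j}-\frac{m_j}{m_j'}\Big)=-Q'(s_1)-Q'(s_2).$$
By Proposition \ref{prop:Q}, both sides vanish and $s'=Bs$ for a constant matrix $B$. Since $\tau_j=2\det(b_j,c_j)$ is the same for both surfaces, $\det B=1$. Since $Bc_j\perp Bb_j$, each $c_j$ is an eigenvector of $B^*B$. The forces are not all parallel, so two of the $c_j$ are neither proportional nor orthogonal. Hence $B^*B$ is scalar and $B\in SU(2)$.

Case (2) is proved in the same way, with $(b_j,c_j,m_j)$ replaced by $(s,2s_{\zb},U)$ at each point of $X$. The middle term becomes $\int(U'/U-U/U')H\,dA$, we have $H\,dA=\det(s,2s_{\zb})\,dx\,dy$, and the normals of a closed surface are not all parallel.\cqfd

\section{Classification in genus zero}
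\subsection{Ground states}
Let $X=\CC$, with a coordinate in which all $p_j$ are finite. The sections on which $Q$ is defined are the functions $\sum c_j(f)/(z-p_j)$. Given positive numbers $m_1,\dots,m_n$, define a skew-symmetric matrix $A$ by
$$A_{jk}=\frac{\sqrt{m_jm_k}}{p_j-p_k}\quad\mbox{for }j\neq k,\qquad A_{jj}=0.$$
Matrices of this kind appear in \cite{KS,KUY}. If $c_j(f)=\sqrt{m_j}\,x_j$ with $x\in\C^n$, then $\sqrt{m_j}\,b_j(f)=(Ax)_j$, so
$$Q(f)=|x|^2-|Ax|^2.$$
For the pair
\begin{equation}\label{eq:s}
s=\sum_j\frac{\sqrt{m_j}}{z-p_j}\,(x_j,y_j),
\end{equation}
Equation \eqref{eq:end} reads
\begin{equation}\label{eq:system}
y=\overline{Ax},\qquad x=-\overline{Ay}.
\end{equation}
Equivalently, $A^*Ax=x$ and $y=\overline{Ax}$. In that case $A^*Ay=y$ and $|y|=|x|$, and $y\perp x$ because $A$ is skew-symmetric.

\begin{definition}
A ground state is a non-zero pair \eqref{eq:s} solving \eqref{eq:system}, where the $m_j$ are positive and the operator norm $\|A\|$ equals $1$.
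\end{definition}

\begin{proposition}\label{prop:ground}
Let $s$ be a ground state.
\begin{enumerate}
\item All $c_j$ are non-zero and $s$ has no zero on $\CC$. So $s$ defines an $n$-noid.
\item The eigenvalue $1$ of $A^*A$ has multiplicity two. The solutions of \eqref{eq:system} are the pairs $qs$ with $q\in\R\cdot SU(2)$.
\item If $n\geq3$, the forces are not all parallel.
\end{enumerate}
\end{proposition}
Proof:
\begin{enumerate}
\item If $c_j=0$ then $b_j=0$, so $s$ vanishes at $p_j$. It therefore suffices to exclude a zero of the section $s$ at a point $a\in\CC$. Let $\phi$ be a M\"obius function with its pole at $a$. Then $\phi s$ is regular at $a$. Its coefficients at $p_j\neq a$ are $\phi(p_j)c_j$ and $\phi(p_j)b_j+\phi'(p_j)c_j$. Using $b_j\perp c_j$ and $|c_j|=m_j|b_j|$, we obtain
$$Q(\phi s_1)+Q(\phi s_2)\leq-\sum_{p_j\neq a}m_j|\phi'(p_j)|^2|c_j|^2<0.$$
This contradicts $\|A\|=1$.
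\item By Point (1), evaluating $s$ at a point of $M$ is an injective $\R$-linear map from the eigenspace to $\C^2$. So the eigenspace is spanned by $x$ and $y$. The pairs $qs$ are solutions and already fill four real dimensions.

We record a consequence for later use.
\begin{itemize}
\item[($*$)] Let $\|A_0\|=1$, and let $1$ be an eigenvalue of $A_0^*A_0$ of multiplicity two. If $A$ is skew-symmetric, is close to $A_0$, and \eqref{eq:system} has a non-zero solution, then $\|A\|=1$.
\end{itemize}
Indeed, $x$ and $y$ account for both eigenvalues of $A^*A$ near $1$.
\item Otherwise, after a rotation, each $c_j$ lies on a coordinate axis of $\C^2$. The L\'opez--Ros deformation \cite{LR} $s^t=(e^ts_1,e^{-t}s_2)$ then solves \eqref{eq:end} with masses $e^{\pm2t}m_j$, the sign depending on the axis. The set of $t$ for which it is a ground state is closed, and it is open by ($*$). So it is $\R$. But two indices $j,k$ carry the same sign, and then $A_{jk}$ is unbounded in $t$.\cqfd
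\end{enumerate}

\begin{proposition}\label{prop:criterion}
For $n\geq3$, an $n$-noid of genus zero is Alexandrov-embedded if and only if its spinor is a ground state.
\end{proposition}
Proof: if it is Alexandrov-embedded, then $m_j>0$ by Lemma \ref{lem:sign} and $\|A\|\leq1$ by Proposition \ref{prop:Q}. Equation \eqref{eq:system} forces $\|A\|=1$.

Conversely, the pairs $(p,m)$ with $\|A\|=1$ form a path-connected set, because $A$ is homogeneous of degree one in $m$. By Proposition \ref{prop:ground}, the ground states form a bundle over this set with fiber $\C^2\setminus\{0\}$, and each of them defines an $n$-noid. The symmetric $n$-noid of Jorge and Meeks is Alexandrov-embedded (it corresponds to the regular polygon in \cite{cosin-ros}), so it belongs to this family by the first part. By Proposition \ref{prop:persist} in Appendix \ref{app}, the whole family is Alexandrov-embedded.\cqfd

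\subsection{Prescribing the necksizes}
We prove Points (1) to (3) of Theorem \ref{thm:main}. For an Alexandrov-embedded $n$-noid, the necksizes are positive and the forces add up to zero. The forces are not all parallel, by Propositions \ref{prop:ground} and \ref{prop:criterion}. Hence \eqref{eq:polygon} holds. The sphere has only one spin structure, so uniqueness follows from Theorem \ref{thm:unique}.

For existence, write $m_j=e^{u_j}$ and $\Lambda(u)=\log\|A\|$. Adding $t$ to all the $u_j$ adds $t$ to $\Lambda$. The top eigenvalue of $A^*A$ always has multiplicity two, so $\Lambda$ and the top eigenspace are real-analytic in $(p,u)$. Where $\Lambda=0$, take a solution of \eqref{eq:system} with $|x|=|y|=1$. It maximizes $\Re(y^TAx)$ among unit vectors, so
\begin{equation}\label{eq:gradient}
\frac{\partial\Lambda}{\partial u_j}=\Re\Big(y^T\frac{\partial A}{\partial u_j}x\Big)
=\frac{|x_j|^2+|y_j|^2}2=\frac{\tau_j}{\sum_k\tau_k}.
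\end{equation}

Now let $\tau$ satisfy \eqref{eq:polygon}, scaled so that $\sum\tau_j=1$. The function $\Lambda(u)-\sum\tau_ju_j$ descends to $\R^n/\R(1,\dots,1)$. If, say, $u_1\geq u_2\geq\dots\geq u_n$, the bound $\|A\|\geq|A_{12}|$ gives
$$\Lambda(u)-\sum\tau_ju_j\geq\big(\tfrac12-\tau_1\big)(u_1-u_2)+\sum_{j\geq3}\tau_j(u_2-u_j)-\log|p_1-p_2|.$$
So the function is proper and attains its minimum. We represent the minimum by a point where $\Lambda=0$. By Equation \eqref{eq:gradient}, a suitably scaled ground state at this point has necksizes $\tau$.

For analyticity, by the Implicit Function Theorem, it suffices to show that $\nabla\Lambda$ has injective differential on $\{\Lambda=0\}$. Consider a curve of ground states with $p$ fixed and $\sum\tau_j=1$, and assume that $\dot\tau=0$ at some time. Differentiating \eqref{eq:tau} and \eqref{eq:end} gives
$$2\Re\langle\dot c_j,c_j\rangle=\dot u_j|c_j|^2,\qquad m_jJ\dot b_j=\dot c_j-\dot u_jc_j.$$
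Hence $m_j|\dot b_j|=|\dot c_j|$, so $Q(\dot s_1)+Q(\dot s_2)=0$ and $\dot s=Bs$ for a constant matrix $B$. Differentiating $2\det(b_j,c_j)=\tau_j$ shows that $B$ is trace-free. Differentiating $c_j\perp b_j$ shows that each $c_j$ is an eigenvector of $B+B^*$. The forces are not all parallel, so $B+B^*=0$. Therefore $\dot u=0$.\cqfd

\subsection{Non-degeneracy}
We prove Point (4) of Theorem \ref{thm:main}, using a form of the conjugation of Jacobi fields \cite{MR}. Let $w$ be a Jacobi field which is $o(|F|^{-1})$ at all ends. The Jacobi equation $\Delta w+|\nabla N|^2w=0$ is conformally invariant and $N$ is smooth on $\CC$. So $w$ extends smoothly to $\CC$, with $w=dw=0$ at each $p_j$.

The entries of the matrix $P=2ss^*/|s|^2-I_2$ are linear in $N$, so they also solve the Jacobi equation. Hence the $\mathfrak{su}(2)$-valued form $i(P*dw-w*dP)$ is closed on $\CC$. Let $\mu$ be an $\mathfrak{su}(2)$-valued primitive and put $q=wI_2+\mu$, which takes values in $\R\cdot SU(2)$.

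Since $Ps=s$ and $s$ is holomorphic on $M$, we have $P_{\zb}s=0$. Using $*d\zb=i\,d\zb$,
$$q_{\zb}\,s=w_{\zb}s-(w_{\zb}P-wP_{\zb})s=0.$$
So $qs$ is holomorphic on $M$. Since $dq(p_j)=0$, its coefficients at $p_j$ are $q(p_j)c_j$ and $q(p_j)b_j$. They satisfy \eqref{eq:end} with the same $m_j$. By Proposition \ref{prop:ground}, $qs=q_0s$ for a constant $q_0\in\R\cdot SU(2)$. Non-zero elements of this real vector space are invertible, so $q=q_0$. Hence $w$ is constant, and so is zero.\cqfd

\section{Prescribing the forces}
In this section we prove Theorem \ref{thm:flux}. Fix $p_1,p_2,p_3$. Let $Z_n$ be the space of pairs $(p,s)$, where the $p_j$ are distinct and $s$ is a pair of meromorphic sections of $S$ with at most simple poles at the $p_j$ and no other pole. In a coordinate with $p_1=\infty$, it is an open subset of $\C^{3n-3}$. The map
$$\P:Z_n\to V_n\otimes\C,\qquad \P_j=-2\omega(c_j,b_j)$$
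is holomorphic and rational, and its source and target have the same dimension. By ($*$), the ground states form an open subset of $\P^{-1}(V_n)$. The spinors $s$ and $-s$ define the same surface, and we count them as one.

\subsection{Compactness}
\begin{lemma}\label{lem:compact}
Let $3\leq\ell\leq n$. Consider a sequence of ground states in $Z_n$ whose forces converge to $(v,0,\dots,0)$, where $v\in V_\ell$ is indecomposable. Along a subsequence, $(p_j,m_j,c_j)_{j\leq\ell}$ converges to the data of a ground state with $\ell$ ends and forces $v$.
\end{lemma}
Proof: we may assume that the $p_j$ converge in $\CC$, and choose a coordinate in which the limits are finite. Put $e_j=(x_j,y_j)$, so $|e_j|^2=\tau_j/2$. We may also assume that $A$ and the $e_j$ converge, and we mark their limits with $\infty$. Then $e_j^\infty\neq0$ exactly when $j\leq\ell$. From now on all indices are at most $\ell$. We have
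$$v_i=-2\sum_kA^\infty_{ik}\,\omega(e_i^\infty,e_k^\infty).$$
Join $i$ and $k$ by an edge if $A^\infty_{ik}\neq0$.

This graph is connected after removing any one vertex $j$. Otherwise, let $I$ be one of the components that remain. By skew-symmetry,
$$\sum_{i\in I}v_i=-2\,\omega\Big(e_j^\infty,\sum_{i\in I}A^\infty_{ij}e_i^\infty\Big).$$
This vector is real, so it is parallel to $\nu(e_j^\infty)$, hence to $v_j$. This contradicts indecomposability. Since $\ell\geq3$, the graph itself is also connected.

Fix $j$. For distinct $i,k\neq j$, the quantity
\begin{equation}\label{eq:distance}
\Big|\frac{A_{ij}A_{kj}}{A_{ik}}\Big|=m_j\Big|\frac1{p_i-p_j}-\frac1{p_k-p_j}\Big|
\end{equation}
satisfies the triangle inequality in $(i,k)$. It stays bounded along the sequence if $i,k$ are adjacent. So it stays bounded for all $i,k$, and any two neighbors of $j$ are adjacent. The graph is therefore complete.

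The cross-ratios of $p_1,\dots,p_\ell$ are quotients of products of entries of $A$, so they stay away from $0$ and $\infty$. Three of the points are fixed, so the limit points are distinct. By \eqref{eq:distance}, the $m_j$ have positive finite limits. The limit data solve \eqref{eq:system} with a matrix of norm at most one, so they define a ground state.\cqfd

\subsection{Counting}
Let $v\in V_n$ be indecomposable. By Lemma \ref{lem:compact}, the ground states with forces $v$ form a compact open subset of the analytic set $\P^{-1}(v)$. A compact analytic subset of an open set of $\C^{3n-3}$ is finite. Let $d_n(v)$ be the number of these ground states, each counted with the local multiplicity of $\P$, which is positive.

The total multiplicity of a holomorphic map near an isolated preimage does not change when the value is perturbed. By openness and Lemma \ref{lem:compact}, $d_n(v)$ is locally constant. The decomposable $v$ form an algebraic subset of codimension two, whose complement is connected. So $d_n(v)$ is a constant $d_n$. The critical values of $\P$ lie in a proper complex algebraic subset, which does not contain $V_n$. Outside it all multiplicities are one. It remains to prove that $d_n=(n-2)!$.

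Two non-collinear elements of $V_3$ with the same lengths differ by a unique rotation. So $d_3=1$ by Theorem \ref{thm:main}.

Let $n\geq4$, and fix an indecomposable regular value $v^0\in V_{n-1}$. There are $d_{n-1}$ ground states $s^0$ with forces $v^0$, and their Gauss maps have degree $n-2$. Choose a unit vector $e$, parallel to none of the $v^0_j$, such that $-e$ is a regular value of all these Gauss maps. There are $(n-2)d_{n-1}$ pairs $(s^0,a)$ with $\nu(s^0(a))=-e$, and $a$ is never an end.

Choose indecomposable $v^\epsilon\in V_n$ with $v_n^\epsilon=\epsilon e$ and $v^\epsilon\to(v^0,0)$ as $\epsilon\downarrow0$. This is possible because the indecomposable set is dense and invariant under rotations and dilations. In a coordinate where all the ends of the $s^0$ and all the points $a$ are finite, write
$$s=\tilde s+\frac{\epsilon\,\tilde c}{z-p_n},$$
where $\tilde s$ has poles at $p_1,\dots,p_{n-1}$ only. The equation $\P=v^\epsilon$ is equivalent to
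\begin{equation}\label{eq:induction}
\P_j=v_j^\epsilon\quad\mbox{for }j\leq n-2,\qquad -2\omega(\tilde c,\tilde s(p_n))=e.
\end{equation}
At $\epsilon=0$, each pair $(s^0,a)$ gives the solution
$$\tilde s=s^0,\qquad p_n=a,\qquad \tilde c=\frac{Js^0(a)}{2|s^0(a)|^2}.$$
The differential of the system at this solution is block-triangular. The first block is invertible because $v^0$ is a regular value. The second is
$$(\dot c,\dot p)\mapsto-2\omega(\dot c,s^0(a))-2\dot p\,\omega(\tilde c,(s^0)'(a)).$$
Neither $\tilde c$ nor $(s^0)'(a)$ is a multiple of $s^0(a)$, so their symmetric product is not divisible by $s^0(a)$. Hence the second block is invertible too.

For small $\epsilon>0$, each pair thus yields exactly one nearby solution of \eqref{eq:induction}, with multiplicity one. Its forces are real, so it satisfies \eqref{eq:end}, with positive masses and $m_n\to0$. Its matrix $A$ tends to that of $s^0$ bordered by zeros. By ($*$) it is a ground state.

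Conversely, take ground states with forces $v^\epsilon$ along a sequence $\epsilon\to0$. By Lemma \ref{lem:compact}, a subsequence of $\tilde s$ converges to some $s^0$. Since $s^0$ has no zero and all its residues are non-zero, $\nu(\tilde s)\to\nu(s^0)$ uniformly on $\CC$. We have $b_n=\tilde s(p_n)$, $\nu(b_n)=-e$ and $\tilde c=Jb_n/(2|b_n|^2)$. So a subsequence converges to one of the above solutions at $\epsilon=0$, and we have found all ground states with forces $v^\epsilon$. Hence $d_n=(n-2)d_{n-1}$.\cqfd

\section{Mean convex spheres}
In this section we prove Theorem \ref{thm:sphere}. By uniformization, a metric on the sphere can be written $U^2|dz|^2$ on $\CC$. The operator $\bar\partial$ is invertible on sections of $S=\mathcal O(-1)$. So the equation
$$2(Tf)_{\zb}=U\bar f$$
defines a compact antilinear operator $T$, for the inner product $\langle f,h\rangle=\int Uf\bar h\,dx\,dy$. Integration by parts gives $\langle Tf,h\rangle=-\langle Th,f\rangle$. Hence $-T^2$ is linear and self-adjoint, with $\langle-T^2f,f\rangle=\|Tf\|^2$. It is the inverse of the square of the Dirac operator of $U^2|dz|^2$ on sections of $S$, so $\lambda_1=1/\|T\|$.Equation \eqref{eq:dirac} reads $Ts_1=s_2$, $Ts_2=-s_1$. The inequality $Q\geq0$ means $\|T\|\leq1$. By Proposition \ref{prop:Q}, an Alexandrov-embedded mean convex sphere therefore has $\lambda_1(H^2|dF|^2)=1$.

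Conversely, scale a given $U$ so that $\|T\|=1$. Let $E=\ker(1+T^2)$, which is non-zero and consists of smooth sections. Each $s_1\in E\setminus\{0\}$ gives a solution $s=(s_1,Ts_1)$ of \eqref{eq:dirac}.

We claim that $s$ has no zero. Suppose that $s(a)=0$, and let $\phi$ be a M\"obius function with its pole at $a$. Then $\phi s$ is bounded, so $2(\phi s)_{\zb}=\phi\,UJs$ holds across $a$ in the sense of distributions. This means
$$T(\bar\phi s_1)=\phi s_2,\qquad T(\bar\phi s_2)=-\phi s_1.$$
It follows that
$$\|\phi s_2\|\leq\|\bar\phi s_1\|=\|\phi s_1\|\leq\|\bar\phi s_2\|=\|\phi s_2\|.$$
So equality holds throughout, and $\bar\phi s_1\in E$. Then $T(\phi s_2)=-\bar\phi s_1$, that is, $2(\bar\phi s_1)_{\zb}=-U\bar\phi\,\bar s_2$. Comparing with \eqref{eq:dirac}, we find $\overline{\phi'}s_1=0$, a contradiction.

As in Proposition \ref{prop:ground}, evaluation at a point shows that $E$ is spanned by $s_1$ and $s_2$. So $s$ is unique up to $\R^+\cdot SU(2)$. By Equation \eqref{eq:weierstrass}, it defines an immersion $F$ with $H>0$ and $H^2|dF|^2=U^2|dz|^2$, unique up to similarity.

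Finally, join the round metric to $U$ by a smooth path $U_t$ of positive densities, scaled so that $\|T\|=1$. The multiplicity is constant along the path, so the scaling factor and the corresponding immersions can be taken smooth in $t$. The first immersion is a round sphere. By Proposition \ref{prop:persist}, $F$ is Alexandrov-embedded. Both points of the theorem follow.\cqfd

\appendix
\section{Persistence of Alexandrov-embeddedness}\label{app}
We prove that Alexandrov-embeddedness cannot be lost along a deformation. Arguments of this type are well known: see \cite{cosin-ros} for $n$-noids and \cite{HKS} for mean convex surfaces in the 3-sphere.

\begin{lemma}\label{lem:collar}
Let $F$ be an Alexandrov-embedded $n$-noid or closed mean convex surface, whose principal curvatures satisfy $|\kappa_i|\leq\kappa$. Then the inward normal exponential map embeds $M\times[0,1/\kappa)$ in $W$.
\end{lemma}
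Proof: the cut distance along the inward normal is positive and continuous. By Lemma \ref{lem:ends}, it tends to infinity at the ends. Let $r$ be its minimum and assume that $r<1/\kappa$. There is no focal point at distance $r$, so two distinct normal segments of length $r$ have the same endpoint.

The two corresponding pieces of the parallel surface at distance $r$ bound disjoint collars. So they are tangent at that point, and each lies on the side of the other into which $N$ points. With respect to $N$, their mean curvature is
$$\frac12\sum_i\frac{\kappa_i}{1-r\kappa_i}=H+\frac r2\sum_i\frac{\kappa_i^2}{1-r\kappa_i}\geq0.$$
By the strong maximum principle, the two pieces coincide and this quantity vanishes. Then an open subset of $M$ is planar, which is impossible.\cqfd

\begin{proposition}\label{prop:persist}
Let $F_t$, $0\leq t\leq1$, be either a smooth family of closed mean convex surfaces, or a family of $n$-noids of genus zero whose data $(p,s)$ are continuous in $t$. If $F_0$ is Alexandrov-embedded, so is $F_1$.
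\end{proposition}
Proof: the family has a common curvature bound $\kappa$. In the case of $n$-noids, normalizing translations continuously, it also has a common admissible radius $R$. It suffices to find $\delta>0$ such that if $F_t$ is Alexandrov-embedded and $|t'-t|<\delta$, then so is $F_{t'}$.

Attach an outer normal collar to the filling $W_t$ of $F_t$. By Lemma \ref{lem:collar}, $M\times(-1/\kappa,1/\kappa)$ embeds in the enlarged manifold. Hence every compactly supported normal graph $F_t+wN_t$ with $|w|<1/\kappa$ bounds a domain diffeomorphic to $W_t$, and is Alexandrov-embedded. In the closed case, $F_{t'}$ is a reparametrization of such a graph when $\delta$ is small, uniformly in $t$.

For $n$-noids, the same is true of the part of $F_{t'}$ in the ball $|x|\leq4R$, with $w$ uniformly small in $C^1$. Cut off $w$ between the radii $2R$ and $3R$. We obtain an Alexandrov-embedded immersion for which $R$ is still admissible, and which agrees with $F_{t'}$ over a neighborhood of the ball $|x|\leq R$. By Lemma \ref{lem:ends}, the part of its filling outside this ball consists of its $n$ regions $\Omega_j$. Replace them by the regions $\Omega_j$ of $F_{t'}$, each of which is compactified by one boundary point. The result is a filling of $F_{t'}$.\cqfd

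\end{document}
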